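\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Hyp}{{\mathbb H}^3}
\newcommand{\til}{\widetilde}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\dch}{d_{\rm ch}}

\begin{document}

\title[Modulus of continuity of Cannon-Thurston maps]{Distortion and the Modulus of Continuity of Cannon-Thurston Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the modulus of continuity of the Cannon-Thurston map of a Kleinian group above and below in terms of the distortion of its orbit map, with optimal exponents. This holds for all pared manifolds with incompressible boundary, and more generally whenever the degenerate ends admit Minsky models. For the fiber of the figure-eight knot complement the modulus is comparable to $1/\log\log(1/\delta)$.
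\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper has three goals:\\
1) To strengthen the continuity statement of Das and Mj \cite[Theorem 3.8]{DM} to a two-sided estimate for the modulus of continuity, with no assumption on the injectivity radius. See Theorem \ref{main}.\\
2) To show that neither exponent in this estimate can be improved. See Theorem \ref{sharp}.\\
3) To show that the thick part of a convex core grows at exponential rate at most $\frac12$, although paths may take short cuts through tubes and cusps. See Theorem \ref{growth}.

\smallskip

The third result is our main tool. An object of bounded size at distance $r$ has visual size about $e^{-r}$. As $\frac12<1$, a path that visits each part of the quotient manifold a bounded number of times is too short to go around a large ball centered in the thick part. Hence geodesics follow such paths.

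We now state the main result. Let $\Gamma$ be a non-elementary, torsion-free, geometrically finite Kleinian group. Let $\rho:\Gamma\to PSL_2({\mathbb C})$ be a discrete faithful representation taking parabolics to parabolics; it may create new parabolics. Put $N^h=\Hyp/\rho(\Gamma)$. Let $Y$ and $X$ be the convex hulls of the limit sets of $\Gamma$ and $\rho(\Gamma)$ respectively. The group $\Gamma$ acts on both. Fix a base point $o$ in each, write $|g|_Y=d_Y(o,go)$ and $|g|_X=d_X(o,go)$, and set
$$\phi(n)=\min\{|g|_X : g\in\Gamma,\ |g|_Y\ge n\}.$$
This is the inverse of the distortion function. The modulus of continuity of the Cannon-Thurston map $\partial i$ between the limit sets, in the spherical metrics, is
$$\omega(\delta)=\sup\{|\partial i(\xi)-\partial i(\xi')| : |\xi-\xi'|\le\delta\}.$$

\noindent{\bf Theorem \ref{main}:} {\it Suppose that each degenerate end of $N^h$ admits a Minsky model; this is automatic if the pared manifold of $N^h$ has incompressible boundary. Then the Cannon-Thurston map exists, and there is $C$ such that for all $n\ge1$
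$$C^{-1}e^{-\phi(Cn)/2}\ \le\ \omega(e^{-n})\ \le\ Ce^{-\phi(n/C)/4}.$$
If the injectivity radius of $N^h$ is bounded below, then $4$ can be replaced by $2$.}

\smallskip

Both exponents are optimal. The exponent $\frac14$ is attained by the sphere-filling curve of the figure-eight knot complement, for which we obtain $\omega(\delta)\asymp 1/\log\log(1/\delta)$.

The theorem is unconditional in the whole setting of \cite{DM} and in the doubly degenerate case excluded there. For compressible ends we do not construct the model. We assume it, as does the general existence theorem of Mj \cite{Mj17}; see Section \ref{models}. The description of point preimages in \cite{DM,Mj17} is not addressed here.

\smallskip

Existence of Cannon-Thurston maps is due to Floyd \cite{Fl}, Cannon and Thurston \cite{CT}, Minsky \cite{Min94} and McMullen \cite{McM}, among others, in special cases, and to Mj and Das--Mj \cite{Mj14,DM,Mj17} in general. The closest quantitative results are the following two. Miyachi \cite{Miy} bounded $\omega$ from above for surface groups with bounded geometry and no parabolics, and showed that H\"older continuity fails for the degenerate ones. Baker and Riley \cite{BR20} bounded $\omega$ from below in terms of distortion, for hyperbolic subgroups of hyperbolic groups. Our lower bound is an elementary variant of theirs, and the substance of Theorem \ref{main} is the upper bound. It has no analogue for general hyperbolic subgroups or in high dimensions, where the map need not exist \cite{BR13,Du}.

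Our proof does not use the earlier existence theorems, but it borrows several ideas. Summing visual lengths goes back to Floyd \cite{Fl}. Projecting paths onto a geodesic of the source is the idea behind Mitra's ladders \cite{Mit}; related projections occur in \cite{LMS,KR}. Theorem \ref{growth} is a counterpart of the Volume Growth Theorem of Brock, Canary and Minsky \cite{BCM}, which gives polynomial growth when paths are confined to the thick part. The compressible case of Proposition \ref{qg} is close to results of Otal \cite{Ot} and Kleineidam and Souto \cite{KS} on the Masur domain.

\section{Background}

The letter $C$ denotes a constant that depends only on $\Gamma$, $\rho$ and choices fixed once and for all. Its value may change from line to line. The words \emph{bounded}, \emph{uniform} and \emph{near} refer to such constants.

\subsection{Hyperbolic Geometry}

We use four standard facts.
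\begin{itemize}
\item[(H1)] A geodesic segment at distance $r$ from $x\in\Hyp$ subtends an angle at most $Ce^{-r}$ at $x$.
\item[(H2)] The geodesic joining the ends of a path made of $m$ geodesic segments lies within $C\log(m+1)$ of the path.
\item[(H3)] Let $z,z'$ be the nearest point projections of $w,w'$ to a geodesic segment. Then $z$ is near $z'$, or both are near $[w,w']$.
\item[(H4)] Let $H$ be a geometrically finite Kleinian group which is a free or surface group. Word geodesics of $H$ that follow cosets of parabolic subgroups only for a bounded time map to uniform quasigeodesics of $\Hyp$. This is a consequence of relative hyperbolicity \cite{Fa,Bow12}.
\end{itemize}

\begin{lemma}\label{noncomm}
Suppose that $a,b\in\Gamma$ do not commute, and that each moves both $p,q\in Y$ by at most $W\ge1$. Then $d_Y(p,q)\le CW$.
\end{lemma}

\begin{proof}
Suppose that $d=d_Y(p,q)$ is a large multiple of $W$, and let $m$ be the midpoint of $[p,q]$. The segments $[p,q]$, $a[p,q]$, $b[p,q]$ are exponentially close around $m$. So on the ball of radius $10W$ about $m$, each of $a,b$ is within $e^{-d/2+CW}$ of a screw motion along the line $pq$. Such screw motions commute. Hence $[a,b]$ and its conjugates by $a$ and $b$ move $m$ by less than the Margulis constant, and so they have the same fixed points. Then $a$ and $b$ preserve this fixed set. Thus $\langle a,b\rangle$ is elementary and torsion-free, hence abelian, a contradiction.
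\end{proof}

The {\bf depth} of a point in a set is its distance from the complement.

\begin{lemma}\label{tube}
Let $T$ be a horoball, or the closed $r$-neighborhood ($r\ge0$) of the axis of a loxodromic $\alpha$ of bounded translation length.\\
1) Points of $\partial T$ at distance $\ell$ are joined in $\partial T$ by a path of length at most $C\sinh(\ell/2)$.\\
2) Let $y,y'$ be near $T$, and let $x\in[y,y']$ have depth $e$ in $T$. Then either one of $y,y'$ is within $e+C$ of $x$, or $T$ is a tube and there are integers $p,q$ with $pq\ge0$ such that $\alpha^py$ and $\alpha^{-q}y'$ are within $e+C$ of $x$.
\end{lemma}

\begin{proof}
1) On a horosphere the intrinsic distance is $2\sinh(\ell/2)$. On a tube, points with axial separation $\sigma$ and angular separation $\theta\le\pi$ satisfy
$$2\sinh^2(\ell/2)=\cosh^2r\,(\cosh\sigma-1)+\sinh^2r\,(1-\cos\theta),$$
and their intrinsic distance is at most $\sigma\cosh r+\theta\sinh r$.

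2) Let $f$ be the distance to the axis. Along a geodesic, $\sinh^2f$ has the form $A\cosh^2\tau+B\sinh^2\tau$ with $A,B\ge0$, or is a limit of translates of such functions. So moving from $x$ for time $\tau$, in a direction in which $f$ does not decrease, multiplies $\sinh f$ by at least $\cosh\tau$. If $f(x)\ge1$ this gives the first alternative. The same argument with a Busemann function handles horoballs. If $f(x)<1$ then $r\le e+1$. The projections of $y,y'$ to the axis lie on opposite sides of that of $x$, and powers of $\alpha$ bring them near it. This gives the second alternative.
\end{proof}

\subsection{Cannon-Thurston Maps}

A {\bf Cannon-Thurston map} $\partial i$ is a continuous extension, to the limit set of $\Gamma$, of the map $go\mapsto go$ from the orbit in $Y$ to the orbit in $X$. Define
\begin{align*}
M(n)&=\inf\{d_X(o,[go,g'o]) : g,g'\in\Gamma,\ d_Y(o,[go,g'o])\ge n\},\\
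\Delta(r)&=1+\max\{|g|_Y : |g|_X\le r\},
\end{align*}
where each geodesic is taken in the space indicated by the metric. By discreteness, $\Delta$ is finite and $\phi(n)\to\infty$.

Fix an invariant system of disjoint horoballs at the parabolic points of $Y$, missing $\Gamma o$. Every point of $Y$ outside them is near $\Gamma o$. For $p$ in a fixed parabolic subgroup of $\Gamma$ we have $|p|_X=|p|_Y+O(1)$, as both are twice the logarithm of the word length up to a bounded error. Cutting $[o,go]\subset Y$ at the horoballs therefore gives a constant $\lambda$ with $|g|_X\le\lambda|g|_Y+\lambda$ for all $g$.

\begin{lemma}\label{modulus}
If $M(n)\to\infty$ then $\partial i$ exists, and
$$C^{-1}e^{-M(n+C)}\le\omega(e^{-n})\le Ce^{-M(n-C)}.$$
\end{lemma}

\begin{proof}
Existence is Mitra's criterion \cite{Mit}. The upper bound follows by passing to limits, since $|\xi-\xi'|\asymp e^{-d(o,(\xi,\xi'))}$.

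For the lower bound use ball models centered at $o$. Fix four pairwise non-commuting elements with loxodromic $\rho$-images, and let $F$ be the set of their attracting fixed points. For each $g$, at most one point of $F$ is visually very close to $g^{-1}o$ in $Y$, and likewise in $X$. So there is a pair $O_g\subset gF$ such that the rays from $o$ to $O_g$ in $Y$, and to $\partial i(O_g)$ in $X$, pass near $go$.

Let $g,g'$ realize $M(n+C)$ up to an error of $1$. For large $C$, the set $O_g\cup O_{g'}$ has diameter at most $e^{-n}$. The pair $\partial i(O_g)$ has diameter comparable to $e^{-|g|_X}$ and lies within Euclidean distance $Ce^{-|g|_X}$ of $go$. The same holds for $g'$. So the diameter of $\partial i(O_g\cup O_{g'})$ is at least a constant times
\[\max\{e^{-|g|_X},e^{-|g'|_X},|go-g'o|\}\asymp e^{-d_X(o,[go,g'o])}.\qedhere\]
\end{proof}

The next lemma should be compared with \cite[Theorem 1.2]{BR20}.

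\begin{lemma}\label{easy}
$M(n)\le\frac12\phi(Cn)+C$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Let $A$ be a large constant and $\epsilon=1/(4\lambda+4)$. Choose $g$ with $m=|g|_Y\ge An$ and $|g|_X=\phi(An)$. Consider the part of $[o,go]\subset Y$ at distance at least $\epsilon m$ from both ends.

If it is not contained in a horoball, it passes near an orbit point $ko$. Replacing $(k,g)$ by $(g^{-1}k,g^{-1})$ if necessary, assume $|k|_X\le d_X(ko,go)$. The Gromov product of $ko$ and $go$ at $o\in X$ is then at most $|g|_X/2$, while $d_Y(o,[ko,go])\ge\epsilon m-C\ge n$. This proves the claim in this case.

Otherwise $g=g_1pg_2$, with $|g_i|_Y\le\epsilon m+C$ and $p$ in one of finitely many parabolic subgroups. Then $\phi(An)\ge(1-2\epsilon-2\lambda\epsilon)m-C\ge An/2-C$. On the other hand $M(n)\le\lambda n+C$, as one sees by taking $g=g'$ to be a power of a fixed loxodromic. So $A\ge4\lambda$ suffices.
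\end{proof}

\subsection{Models of Degenerate Ends}\label{models}

Remove disjoint standard neighborhoods of the cusps from the convex core of $N^h$. By tameness \cite{Bon,Ag,CG}, what remains is the union of a compact set and finitely many neighborhoods $E\cong S\times[0,\infty)$ of degenerate ends. Here $S$ is a compact surface and $\partial S\times[0,\infty)$ lies on the boundaries of rank one cusps.

\begin{defn}\label{modeldef}
A degenerate end {\bf admits a Minsky model} if $E$ can be chosen with the following structure.
\begin{itemize}
\item[(M1)] There are pants decompositions $P_0,P_1,\dots$ of $S$. One obtains $P_{t+1}$ from $P_t$ by replacing a curve $\gamma_t$ by a curve $\gamma'_t$ that meets it minimally in a one-holed torus or four-holed sphere $W_t$. Each curve that occurs does so for one finite interval of indices. Every Hausdorff limit of the $P_t$ as $t\to\infty$ contains the ending lamination $\mu$, which is minimal and filling.
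\item[(M2)] $E$ is a union of {\bf blocks} $B_t$ and {\bf tubes} $T_\alpha$, $\alpha\in\bigcup_tP_t$, with disjoint interiors. The tube $T_\alpha$ is a solid torus with core $\alpha$. The block $B_t$ is $W_t\times[0,1]$ with a trench removed along $\gamma_t$ at the bottom and along $\gamma'_t$ at the top. It is uniformly bi-Lipschitz to one of two standard blocks. Its bottom and top consist of the pants of $P_t$ and of $P_{t+1}$ in $W_t$, and blocks are glued along equal pants. The remaining annuli of $\partial B_t$ lie on the corresponding tubes or cusps.
\item[(M3)] Each $\alpha$ is loxodromic in $N^h$. Either $T_\alpha$ is a Margulis tube whose boundary is a union of annuli of blocks, or it is {\bf small}: it has bounded diameter, meets boundedly many blocks, and its lifts are at bounded Hausdorff distance from the corresponding axes.
\end{itemize}
\end{defn}

\begin{theorem}[Minsky \cite{Min10}, Brock--Canary--Minsky \cite{BCM}]\label{bcm}
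If $S$ is incompressible, then the end admits a Minsky model.
\end{theorem}

This is the Bilipschitz Model Theorem, applied to the cover corresponding to $\pi_1(S)$ and restricted to a neighborhood of the end. The $P_t$ come from a resolution of the hierarchy \cite[Sections 5 and 8]{Min10}, and their convergence to $\mu$ follows from \cite{Kl}. The finitely many tubes of $P_0$ are counted as small. For compressible ends the construction is outlined in \cite[Section 1.3]{BCM}; see also Bowditch's manuscript \cite{BowELT} and the appendix of \cite{Mj17}.

\emph{From now on we assume that all degenerate ends of $N^h$ admit Minsky models.}

A point of the convex core, or of $X$, is {\bf thin} if it lies in the interior of a cusp or a Margulis tube of (M3), or of a lift of one. Otherwise it is {\bf thick}. We take $o$ thick, and let $\bar o$ be its image in $N^h$. Every thick point of the convex core is near a block or near $\bar o$. Since $\alpha$ has a representative of bounded length on $\partial T_\alpha$, the generator of the stabilizer of a lifted tube moves all points near that lift a bounded distance.

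\begin{lemma}\label{deep}
Let $E^+$ be the union of $E$ and the cusps that it meets. Then $\pi_1(S)$ injects into $\pi_1(E^+)$. For each $R$, all but finitely many blocks and tubes of $E$ have their $R$-neighborhoods in $E^+$.
\end{lemma}

\begin{proof}
The cusps are attached along annuli that are $\pi_1$-injective on both sides, which gives the first statement. The frontier of $E^+$ consists of a compact set and the parts of the cusp boundaries outside $E$. Blocks and tubes leave every compact set. By Lemma \ref{tube}(1), a path of length $R$ that enters a cusp far out along $\partial S\times[0,\infty)$ can only leave it into $E$.
\end{proof}

\section{The Growth Theorem}

\subsection{Graphs of Bounded Width}

Let $\NN$ be a graph, possibly with multiple edges, whose vertex set is an interval of non-negative integers. It has {\bf width} at most $w$ if for each $i$ at most $w$ edges join a vertex $\le i$ to a vertex $>i$.

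Suppose we are given a family of finite, infinite or closed edge paths, called {\bf tracks}, which together pass over each edge at most four times. A {\bf move} is a subpath of a track, run in either direction. Fix $K\ge1$, and let a move with $j$ edges cost $\log(1+j/K)$. Let $\kappa(x,v)\in[0,\infty]$ be the infimal total cost of a sequence of moves from $x$ to $v$.

\begin{lemma}\label{graph}
For $s>1$ there is $Z=Z(w,K,s)$ such that $\sum_ve^{-s\kappa(x,v)}\le Z$ for every vertex $x$.
\end{lemma}

\begin{proof}
We induct on $w$. For $w=0$ take $Z=1$.

Let $c_0$ be the first vertex. Let $c_{k+1}$ be the largest among $c_k+1$ and the neighbors of the vertices $\le c_k$, stopping if the vertices run out. Put $I_0=\{c_0\}$ and $I_{k+1}=(c_k,c_{k+1}]$, and let $k(v)$ be the index of the interval containing $v$. An edge changes $k(v)$ by at most $1$. Since the cost is subadditive in $j$,
\begin{equation}\label{layer}
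\kappa(x,y)\ge\log\big(1+|k(y)-k(x)|/K\big).
\end{equation}
If $I_k$ has more than one vertex, an edge starting before $I_k$ ends at its last vertex. Hence the subgraph spanned by $I_k$ has width at most $w-1$. Restrict the tracks to this subgraph. The inductive bound $Z'=Z(w-1,K,s)$ then applies to it.

Consider a sequence of moves from $x$ to $v$. The sequences that stay in $I_{k(v)}$ contribute at most $Z'$ to the sum. For any other sequence, take the last move not contained in $I_{k(v)}$. Say that it goes from $y$ to $y'$ and has $j$ edges. Whether or not $k(y)=k(v)$, this move uses an edge with exactly one end in $I_{k(y)}$. There are at most $2w$ such edges, and so at most $16w$ directed passages of tracks over them. The vertex $y'$ is determined by $k(y)$, by such a passage, and by the number $j'\le j$ of edges that follow it in the move. From $y'$ on, the sequence stays in $I_{k(y')}$. By \eqref{layer}, the sum is at most
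\[Z'+16w\,Z'\sum_{k\in{\mathbb Z}}(1+|k|/K)^{-s}\sum_{j'\ge0}(1+j'/K)^{-s}<\infty.\qedhere\]
\end{proof}

\subsection{Growth of the Convex Core}

\begin{theorem}\label{growth}
For each $s>\frac12$ there is $C_s$ such that every thick point $x$ of the convex core of $N^h$ satisfies
$$\sum_Be^{-s\,d(x,B)}\le C_s.$$
The sum is over the blocks of all ends, and $d$ is the hyperbolic distance in $N^h$.
\end{theorem}

\begin{proof}
Let $\NN$ have a vertex for $\bar o$ and one for each block. For each pair of pants, draw an edge from the block that creates it to the block that removes it; the pants of $P_0$ are created by $\bar o$. Put $\bar o$ first, and order the blocks of all ends by their indices $t$, breaking ties arbitrarily. The edges over any gap form one pants decomposition for each end. So $\NN$ has bounded width.

The annuli on the boundary of a Margulis tube are cyclically ordered, and consecutive ones meet along a boundary curve of a pair of pants. They thus define a closed edge path. The annuli on a rank one cusp define in the same way at most two rays from $\bar o$, which we join into one path. Take these paths, and all single edges, as tracks. A pair of pants has three boundary curves, so each edge is used at most four times.

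Assign to each thick point a vertex near it, choosing a vertex of the corresponding track for a point on the boundary of a thin region that has one. Thick points at distance at most $1$ are assigned vertices at bounded distance in $\NN$. Indeed, by Lemma \ref{tube}(1) they are joined by a path of bounded length that avoids the thin regions, and such a path meets boundedly many blocks and small tubes. Also the annuli have definite width. So by Lemma \ref{tube}(1), a thin geodesic segment of length $\ell$ with thick endpoints corresponds to a move with at most $Ce^{\ell/2}$ edges, together with boundedly many single edges.

Take a shortest geodesic from $x$ to $B$. Cut it into pieces by going each time to the first thick point at distance at least $1$ along it. Apart from a last piece of length less than $1$, each piece has some length $\ell\ge1$, and consists of a part of length at most $1$ followed by at most one thin segment. It is therefore realized by moves of total cost at most
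$$C/K+\log(1+Ce^{\ell/2}/K).$$
If $K$ is large, this is at most $\ell/2$ for all $\ell\ge1$. Hence $\kappa\le d(x,B)/2+C$ for the vertices assigned to $x$ and $B$. Now apply Lemma \ref{graph} with exponent $2s$.
\end{proof}

\begin{defn}
A piecewise geodesic path in $X$ is {\bf $m$-sparse} if each of its segments is of one of two kinds:\\
a) a {\bf step}, of length at most $m$, which is charged to a block, or to $\bar o$, lying within $m$ of its projection to $N^h$;\\
b) a {\bf jump}, with both ends within $m$ of one lift of a tube or cusp, which is charged to that tube or cusp;\\
and if no block, tube or cusp, nor $\bar o$, is charged more than $m$ times. We say {\bf sparse} when $m$ is bounded.
\end{defn}

\begin{cor}\label{follow}
Every thick point of the geodesic joining the ends of a sparse path is near the path.
\end{cor}

\begin{proof}
Let $x$ be such a point, $\bar x$ its projection to $N^h$, and $R>0$ its distance from the path. Treat $\bar o$ as one more block. Transfer the charge of each jump to the block nearest to $\bar x$ among those along its tube or cusp. Since $\bar x$ is thick, this block is at most $C$ further from $\bar x$ than the tube or cusp is. Each block is now charged boundedly often, and a segment charged to $B$ is at distance at least $\max\{R,d(\bar x,B)-C\}$ from $x$.

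The path subtends a total angle at least $\pi$ at $x$. By (H1) and Theorem \ref{growth},
$$\pi\le C\sum_Be^{-\max\{R,d(\bar x,B)\}}\le Ce^{-R/4}\sum_Be^{-\frac34d(\bar x,B)}\le Ce^{-R/4}.$$
So $R$ is bounded.
\end{proof}

\section{Distortion and Kleinian Groups}

We first sketch the argument when $\Gamma$ is a closed surface group. Cut the pants of each $P_t$ into hexagons, using one fixed metric on $S$. For large $t$ a hexagon is long and thin in $\til S$, but it corresponds to a bounded set in $X$. Any two of its points are joined in $X$ by a sparse path that climbs to this set and comes back down. Hexagons are convex, so they behave well under projection to a geodesic $\eta\subset\til S$. With Corollary \ref{follow}, this will show that the geodesic of $X$ with the same ends as $\eta$ follows paths that climb from $\eta$. If it comes close to $o$, we then find elements that are short in $X$ and that locate $\eta$ in $Y$.

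\subsection{Sections}

Fix a degenerate end $E$ and a hyperbolic metric on $S$ with geodesic boundary. Write $\ell_S$ for length in this metric, and realize the $P_t$ by geodesics. Cut each pair of pants into two right-angled hexagons along its three {\bf seams}, the orthogonal arcs joining distinct boundary components.

From now on a {\bf hexagon} is a lift of one of these to $\til S$. A {\bf line} is a lift of a curve of some $P_t$, and a {\bf boundary line} is a lift of a component of $\partial S$. A point of $\til S$ is {\bf generic} if it lies on the boundary of no hexagon. Generic points are dense.

Let $b$ be a line or boundary line with stabilizer $\langle\beta\rangle$. A line $l$ disjoint from $b$ is also disjoint from $\beta l$, so its projection to $b$ is at most one period long. If $b$ is a boundary line, the same holds for the projection of any hexagon. Indeed, the hexagon is either separated from $b$ by a line, or lies between two consecutive seams ending on $b$.

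Fix a lift $\til E\to X$ of the inclusion to the universal cover of $E$. It is equivariant under $\pi_1(S)\to\Gamma$, which need not be injective. By (M2), a line $l$ corresponds to a lifted tube $X_l\subset X$. A hexagon $h$ is determined by the three lines or boundary lines that it touches. So it corresponds to a hexagon on a lifted gluing surface of the model, whose image $X_h\subset X$ has bounded diameter. Choose points $x_h\in X_h$ equivariantly.

A bounded fundamental domain in $\til S$ gives an equivariant map $j:\til S\to\Gamma$. Write $u_Y=j(u)o\in Y$ and $u_X=j(u)o\in X$. The map $u\mapsto u_Y$ is coarsely Lipschitz.

\begin{lemma}\label{step}
Let $u$ be generic, and suppose that the hexagons $h$ of $P_t$ and $h'$ of $P_{t+1}$ containing $u$ are distinct. Then there are hexagons $h_*$ of $P_t$ and $h'_*$ of $P_{t+1}$ such that:\\
1) $h$ and $h_*$ are equal or touch a common lift of $\gamma_t$, and $h'$ and $h'_*$ are equal or touch a common lift of $\gamma'_t$;\\
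2) $h_*$ and $h'_*$ correspond to hexagons at bounded distance in one lift of $B_t$;\\
3) $h_*$ and $h'_*$ are within $C(\ell_S(\gamma_t)+\ell_S(\gamma'_t))$ of $u$.
\end{lemma}

\begin{proof}
The point $u$ lies in a lift $U$ of $W_t$. Let $\Pi,\Pi'\subset U$ be the lifted pants containing $h,h'$. The convex set $\Omega=\Pi\cap\Pi'$ covers a component of $W_t$ cut along $\gamma_t\cup\gamma'_t$. Each such component is an annulus containing one component of $\partial W_t$. So $\Omega$ is bounded by a component $b$ of $\partial U$, with stabilizer $\langle\beta\rangle$, and by a $\beta$-invariant polygonal path whose sides lie alternately on lifts of $\gamma_t$ and $\gamma'_t$. Let $u_0$ be the foot of the perpendicular from $u$ to $b$. Let $h_*\subset\Pi$ and $h'_*\subset\Pi'$ be the hexagons containing $u_0$.

1) Call a lift of $\gamma_t$ \emph{adjacent} if a seam of $\Pi$ joins it to $b$. The perpendicular from a side of $\Omega$ to $b$ projects to a simple arc of the annulus. A simple arc joining distinct boundary components of a pair of pants is isotopic to a seam. So every corner of $\Omega$ lies on an adjacent line.

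The hexagons of $\Pi$ are the vertices of a tree. Those touching $b$ or an adjacent line form a subtree, so their union is convex. It contains $b$ and the corners of $\Omega$, and hence all of $\Omega$. Thus $h$ touches $b$ or an adjacent line. The segment $[u_0,u]$ crosses no seam ending on $b$. So either $h=h_*$, or $h$ lies beyond the seam of $h_*$ that does not end on $b$. In the second case $h$ touches an adjacent line $l$. The hexagons touching $l$ form a subtree containing $h$ and a hexagon touching $b$. This subtree must contain $h_*$. The same argument applies to $h'$.

2) A seam of $h_*$ joins $b$ to a lift $l$ of $\gamma_t$, and a seam of $h'_*$ joins $b$ to a lift $l'$ of $\gamma'_t$. The projections of $l$ and $l'$ to $b$ lie within two periods of $u_0$. Hence the endpoints of $l'$ lie between those of $\beta^{-5}l$ and $\beta^5l$. This condition does not involve the metric. Up to $\pi_1(W_t)$, it leaves a finite list of pairs $(h_*,h'_*)$ that depends only on the topological type of $(W_t,\gamma_t,\gamma'_t)$. Now use (M2).

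3) The element $\beta$ moves each corner of $\Omega$ by at most $2\ell_S(\gamma_t)+2\ell_S(\gamma'_t)$. Lengths of closed geodesics on $S$ are bounded below, so the corners are within $C(\ell_S(\gamma_t)+\ell_S(\gamma'_t))$ of $b$. By convexity, so is $u$.
\end{proof}

\begin{defn}
Let $u$ be generic, and let $h_t$ be the hexagon of $P_t$ containing $u$. The {\bf section} of $u$ is the piecewise geodesic path in $X$ through $u_X,x_{h_0},x_{h_1},\dots$, with the points $x_{h_*},x_{h'_*}$ of Lemma \ref{step} inserted whenever $h_t\ne h_{t+1}$. All the hexagons that occur are called {\bf hexagons of the section}.
\end{defn}

The first segment of a section is a step charged to $\bar o$. The passage from $h_t$ to $h_{t+1}$ consists of at most a jump charged to $T_{\gamma_t}$, a step charged to $B_t$, and a jump charged to $T_{\gamma'_t}$. By (M1) each curve is created at most once and removed once. Hence \emph{finite subpaths of sections are sparse}.

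\subsection{Shadows}

\begin{prop}\label{qg}
The restrictions of $u\mapsto u_Y$ to hexagons and to lines are uniform quasi-isometric embeddings.
\end{prop}

\begin{proof}
The statement is clear for any finitely many orbits of hexagons and lines, because hexagons are compact and stabilizers of lines are loxodromic in $X$, hence in $Y$.

\smallskip
\noindent\emph{Step 1: The restrictions are uniformly proper.} We must bound $d(u,u')$ in terms of $d_Y(u_Y,u'_Y)$. We may take $u,u'$ generic, lying in one hexagon of $P_t$ or in two hexagons of $P_t$ touching one line. We may also assume $t>t_0$, where $t_0$ is a large constant.

Follow the section of $u$ from time $t_0$ to time $t$, jump along the line if necessary, and follow the section of $u'$ back to time $t_0$. This path $\sigma$ is sparse, with a constant independent of $t_0$. Apply Corollary \ref{follow} to its initial subpaths. It shows that each geodesic from the initial point of $\sigma$ to another point of $\sigma$ has its thick points near $\sigma$. Its thin parts lie in tubes or cusps that meet these thick points. If $t_0$ is large, then $\sigma$ uses only blocks and tubes far out in $E$, and by Lemma \ref{deep} all these geodesics project into $E^+$.

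So the projection of $\sigma$ is homotopic in $E^+$, rel endpoints, to the projection of the geodesic joining its ends. It is also homotopic in $E^+$ to the corresponding path through blocks and tubes. Therefore the model hexagons of $u$ and $u'$ at time $t_0$ are joined in the universal cover of $E^+$ by a path of length at most $d_X(u_X,u'_X)+C(t_0)$. By Lemma \ref{deep}, $\pi_1(S)$ acts properly on that cover. Since $P_{t_0}$ has finitely many orbits of hexagons, this gives the required bound.

By (M1), leaves of the lifted lamination $\til\mu$ are limits of lines. So uniform properness holds for leaves too.

\smallskip
\noindent\emph{Step 2: Leaves of $\til\mu$ map to uniform quasigeodesics.} Suppose first that $S$ is incompressible. The presence of $E$ gives $\chi(\Gamma)<0$, so $\Gamma$ has infinite covolume. By a theorem of Thurston \cite[Proposition 7.1]{Mo}, its finitely generated subgroup $\pi_1(S)$ is geometrically finite. As $\mu$ has no closed leaf, its leaves follow any given closed geodesic only for a bounded time. So (H4) applies.

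Now suppose that $S$ is compressible. By the loop theorem, a simple closed geodesic of $S$ bounds a disk $D$ in the relative compact core of $N^h$. The group $\Gamma$ acts, with trivial edge stabilizers, on the tree $\TT$ dual to the lifts of $D$. Parabolic subgroups fix vertices, so the orbit map from $(\Gamma o,d_Y)$ to $\TT$ is coarsely Lipschitz. It suffices to show that leaves make uniform linear progress in $\TT$.

Note that $\pi_1(S)$ fixes no vertex. If $\partial D$ does not separate $S$, a curve crossing it once acts hyperbolically. Otherwise each side of $\partial D$ contains a component of $\partial S$, or forms with $D$ a boundary surface of positive genus of the cut open core. Each side thus has non-trivial image in $\Gamma$. Each of the two images fixes exactly one vertex, and these vertices are different.

A leaf determines an edge path in $\TT$. By Step 1 there is $A$ such that all its crossings of any one edge occur in a subsegment of length $A$. So the parity of the number of crossings is determined by a bounded subsegment, and persists for nearby leaves. Suppose that some leaf crosses some edge an odd number of times. By minimality there is $A'$ such that every leaf segment of length $A'$ contains all the crossings of such an edge. Disjoint segments give distinct edges, and these edges separate the ends of any segment containing them. This gives linear progress.

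Suppose instead that all crossing numbers are even. Given a leaf $l$, orient each edge of $\TT$ towards the side on which $l$ lies outside a segment of length $A$. No two edges point away from each other. The edges pointing away from the vertex determined by $u\in l$ are all crossed within distance $A$ of $u$. So there is a unique vertex $v(l)$ towards which all edges point, and it is determined by a bounded subsegment about any point of $l$. Thus $v$ is equivariant and locally constant on $\til\mu$. By cocompactness it agrees on asymptotic leaves. The complementary regions of $\mu$ are ideal polygons, or crowns around components of $\partial S$. So $v$ is constant on the leaves bounding any lifted region, and it extends to a locally constant function on $\til S$. Then $\pi_1(S)$ fixes a vertex, a contradiction.

\smallskip
\noindent\emph{Step 3: Conclusion.} Let $\zeta$ be a limit of segments lying in hexagons or lines of $P_t$, with $t\to\infty$. By (M1), $\zeta$ does not cross $\til\mu$. Its projection to each boundary line is bounded. So $\zeta$ lies in a leaf, or it consists of a bounded middle part and at most two parts in spikes of a complementary region. By Step 2 these two parts map to uniform quasigeodesics. By Step 1 their images cannot backtrack along each other for more than a bounded distance. Hence $\zeta$ maps to a quasigeodesic with constants independent of $\zeta$.

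By compactness, for any fixed length, the same holds with slightly larger constants for all segments of at most that length in hexagons and lines of $P_t$, once $t$ is large. Local quasigeodesics at a large enough scale are global quasigeodesics, and hexagons are convex. The proposition follows.
\end{proof}

\begin{defn}
A {\bf cell} $c$ consists of a set $X_c\subset X$ and a {\bf shadow} $Y_c\subset Y$, of one of the following kinds.\\
1) For $g\in\Gamma$, the points $go\in X$ and $go\in Y$.\\
2) For a horoball covering a cusp of $N^h$, its intersection with $X$. The shadow is the corresponding horoball of $Y$ if the stabilizer is parabolic in $\Gamma$, and the axis of the stabilizer otherwise.\\
3) For a hexagon or line $c$ of some end, the set $X_c$ with shadow $\{u_Y:u\in c\}$; and all $\Gamma$-translates of these.
\end{defn}

By Proposition \ref{qg}, shadows are uniformly quasiconvex. A {\bf chain} is a sequence of cells in which consecutive shadows are at distance at most $C_0$. Let $\dch$ be the least length of a chain between two cells. The next lemma fixes $C_0$.

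\begin{lemma}\label{chain}
If $C_0$ is large enough, then $\dch(c,c')\le C\,d_X(X_c,X_{c'})+C$ for all cells $c,c'$.
\end{lemma}

\begin{proof}
Cover $X$ by one set for each cell: the lifted tubes, the horoballs, the translates of a compact set, and for each hexagon its neighborhood of a fixed radius in the lifted blocks containing it. By (M2) a unit ball meets boundedly many of these sets. So it suffices to bound $\dch$ for cells whose sets intersect.

There are finitely many orbits of intersecting pairs that involve a translate of the compact set, and a large $C_0$ handles these. For large $C_0$, a hexagon is also at chain distance $1$ from each line it touches, and from the horoball of each boundary line it touches. Two hexagons at bounded distance on the bottom of a lifted block are joined by a path crossing boundedly many seams and lines. So they are at bounded chain distance, and the same holds on the top. A bottom hexagon touches a lift of a component of $\partial W_t$, and so does some top hexagon near it. Finally, a tube or horoball that meets a lifted block is touched by a hexagon near the meeting point. These observations cover all the remaining pairs.
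\end{proof}

\begin{lemma}\label{size}
Let $h$ be a hexagon of the section of $u$. Let $k\in\Gamma$ and $r=d_X(ko,x_h)$. Then $d_Y(ko,u_Y)\le C\Delta(2r+C)$.
\end{lemma}

\begin{proof}
Choose a block $B_t$ on which $h$ lies; for an inserted hexagon take the block of Lemma \ref{step}. Let $\ell$ be the largest $S$-length among $\gamma_t$, $\gamma'_t$ and the components of $\partial W_t$. By the cosine formula for right-angled hexagons, $h$ has diameter at most $C\ell$. By Lemma \ref{step}(3), $d(u,h)\le C\ell$. If $t$ is bounded, it follows that $u_X$ is near $x_h$, and the claim is clear. So let $t$ be large.

An element that moves $x_h$ a bounded distance moves $ko$ by at most $2r+C$ in $X$, and hence by at most $W=\Delta(2r+C)$ in $Y$. Each of the curves above is represented by such an element. Proposition \ref{qg} then gives $\ell\le CW$; the components of $\partial S$ have bounded length in any case.

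Let $a,b$ generate the stabilizers of two of the lines or boundary lines touching $h$. They move $x_h$ a bounded distance, so they move $ko\in Y$ by at most $W$. They move $u$ by at most $C\ell$, so they move $u_Y$ by at most $CW$. They do not commute in $\Gamma$. Otherwise $[a,b]$ would give a loop of bounded length at $x_h$ in $X$, and Lemma \ref{deep} would give $[a,b]=1$ in $\pi_1(S)$. Now apply Lemma \ref{noncomm}.
\end{proof}

\subsection{The Main Theorem}

\begin{theorem}\label{main}
Let $\Gamma$ be a non-elementary, torsion-free, geometrically finite Kleinian group, and let $\rho$ be a discrete faithful representation taking parabolics to parabolics. Suppose that each degenerate end of $N^h=\Hyp/\rho(\Gamma)$ admits a Minsky model, as is the case when these ends are incompressible. Then there is $C$ such that for all $n\ge1$
$$\tfrac14\phi(n/C)-C\ \le\ M(n)\ \le\ \tfrac12\phi(Cn)+C.$$
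The Cannon-Thurston map exists, and
$$C^{-1}e^{-\phi(Cn)/2}\ \le\ \omega(e^{-n})\ \le\ Ce^{-\phi(n/C)/4}.$$
If the injectivity radius of $N^h$ is bounded below, then $4$ can be replaced by $2$ in both statements.
\end{theorem}

\begin{proof}
Fix $g_-,g_+\in\Gamma$. Let $\eta\subset Y$ and $\eta_X\subset X$ be the geodesics from $g_-o$ to $g_+o$. We shall prove
\begin{equation}\label{goal}
d_Y(o,\eta)\le C\Delta\big(4\,d_X(o,\eta_X)+C\big),
\end{equation}
with $2$ in place of $4$ when the injectivity radius is bounded below. This is the lower bound for $M$. Everything else then follows from Lemmas \ref{modulus} and \ref{easy}.

Call a pair $g,g'\in\Gamma$ a {\bf link} if the points $go,g'o\in Y$ both lie within $C_1$ of $\eta$, and both lie within $C_1$ of one shadow. The constant $C_1$ is chosen in Step 1. Let $\LL\subset X$ be the union of the geodesics $[go,g'o]$ over all links. It contains the endpoints of $\eta_X$.

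\smallskip
\noindent\emph{Step 1: Projecting chains.} Let $g=c_0,c_1,\dots,c_m=g'$ be a chain between elements whose orbit points lie within $C_1$ of $\eta$. Put $w_0=go$, and for $i\ge1$ choose $w_i\in Y_{c_i}$ within $C_0+1$ of $Y_{c_{i-1}}$. Let $z_i$ be the projection of $w_i$ to $\eta$. By (H3) and quasiconvexity, either $z_i$ is near $z_{i+1}$, or both are near $Y_{c_i}$. Every point of $Y$ is near some shadow. So in both cases $z_i$ and $z_{i+1}$ are near a common shadow.

If $z_i$ lies in a horoball of $Y$, move it along $\eta$ to the nearer point where $\eta$ leaves that horoball. Choose $g_i$ with $g_io$ near the resulting point. Then $g_io$ and $g_{i+1}o$ are still near the common shadow. Indeed, a point is moved far only if it is deep in a horoball. That horoball must then be the shadow in question, and the point is moved to its boundary.

None of these bounds involves $C_1$. So we can choose $C_1$ such that every pair $g_i,g_{i+1}$ is a link. Moreover $g_0o$ is near $go$ and $g_mo$ is near $g'o$, in $Y$ and hence in $X$. Thus $go$ and $g'o$ are joined in $X$ by $m+2$ geodesic segments lying near $\LL$.

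\smallskip
\noindent\emph{Step 2: The sparse path of a link.} Let $g,g'$ be a link, with common shadow $Y_c$. We join $go$ to $g'o$ in $X$ by a sparse path. If $c$ is an element of $\Gamma$, use one step. If $c$ is a horoball, then $go$ and $g'o$ are near $X_c$, and we use one jump. Otherwise, after translating, $c$ is a hexagon or a line of some $P_t$. Choose generic points $u,u'$ with $u_Y$ near $go$ and $u'_Y$ near $g'o$. Take them in $c$ if it is a hexagon, and in hexagons of $P_t$ touching $c$ if it is a line. Step from $go$ to $u_X$, follow the section of $u$ to time $t$, jump along $X_c$ if $c$ is a line, return along the section of $u'$, and step to $g'o$.

By Lemma \ref{step}(1), the hexagons of the section of $u$, and the lines along which it jumps, are at bounded chain distance from $j(u)$. So every point of the sparse path is near the set of a cell at bounded chain distance from $g$. By Corollary \ref{follow}, this also holds for the thick points of $[go,g'o]$. A thin point of $[go,g'o]$ lies in a tube or horoball whose boundary contains such a thick point. By Lemma \ref{chain}, the statement therefore holds for all points of $[go,g'o]$.

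\smallskip
\noindent\emph{Step 3: $\eta_X$ lies near $\LL$.} Let $a,a'\in\LL$. By Step 2 and Lemma \ref{chain}, their links are joined by a chain of length at most $Cd_X(a,a')+C$. By Step 1 and (H2), the geodesic $[a,a']$ lies within $C\log(d_X(a,a')+2)$ of $\LL$.

Let $x\in\eta_X$ have maximal distance $R$ from $\LL$. Let $x_\pm\in\eta_X$ be the points at distance $2R$ from $x$, or the endpoints if these are closer. Let $a_\pm$ be points of $\LL$ nearest to $x_\pm$. Then $d_X(a_-,a_+)\le6R$, and the segments $[x_\pm,a_\pm]$ stay at distance at least $R$ from $x$. If $R$ is large, thinness of quadrilaterals puts $x$ near $[a_-,a_+]$. So $R\le C\log(6R+2)+C$, and $R$ is bounded.

\smallskip
\noindent\emph{Step 4: The estimate.} Call $y\in X$ {\bf controlled} if
$$d_Y(ko,\eta)\le C\Delta\big(2\,d_X(ko,y)+C\big)\quad\text{for all }k\in\Gamma.$$
The constant here will be enlarged a bounded number of times. Orbit points belonging to links are controlled, by the definition of $\Delta$. By Lemma \ref{size}, so are all vertices of the sparse paths of Step 2. Points near controlled points are controlled.

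We claim that if $y,y'$ are controlled and near one lifted tube or horoball, and $x\in[y,y']$ has depth $e$ in it, then
\begin{equation}\label{jump}
d_Y(ko,\eta)\le C\Delta\big(2\,d_X(ko,x)+2e+C\big)\quad\text{for all }k\in\Gamma.
\end{equation}
Apply Lemma \ref{tube}(2), replacing a small tube by its axis. The first alternative gives \eqref{jump} at once. In the second, let $W$ be the right side of \eqref{jump}. Since $y$ and $y'$ are controlled, the points $\alpha^{-p}ko$ and $\alpha^qko$ of $Y$ are within $W$ of $\eta$. The element $\alpha$ moves $x$ a bounded distance, so it moves $ko\in Y$ by at most $W$. It is loxodromic in $\Gamma$, and its translation length in $Y$ is bounded below because $\Gamma$ is geometrically finite. Hence $ko$ is within $CW$ of a point $z$ on its axis in $Y$. The points $\alpha^{-p}z$ and $\alpha^qz$ are within $CW$ of $\eta$, and $z$ lies between them. Convexity of the distance to $\eta$ proves the claim.

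By Corollary \ref{follow}, a thick point of $\LL$ is near a vertex of a sparse path from Step 2, or near a point of bounded depth on one of its jumps. By \eqref{jump}, all thick points of $\LL$ are controlled.

A thin point $x\in\LL$ lies between two thick points of $\LL$ on the boundary of its tube or horoball. Its depth satisfies $e\le d_X(o,x)$, since $o$ is thick. So \eqref{jump} with $k=1$ gives
$$d_Y(o,\eta)\le C\Delta\big(4\,d_X(o,x)+C\big)\quad\text{for every }x\in\LL.$$
With Step 3 this proves \eqref{goal}. If the injectivity radius is bounded below, then $e$ is bounded and we get $2$ in place of $4$.
\end{proof}

\subsection{Optimality of the Exponents}

\begin{theorem}\label{sharp}
1) Let $\Gamma$ be a Fuchsian once-punctured torus group, and let $\rho$ identify it with the fiber group of the figure-eight knot complement. Then $\phi(n)=4\log\log n+O(1)$ as $n\to\infty$, and
$$\omega(\delta)\asymp\frac1{\log\log(1/\delta)}\quad\text{as }\delta\to0.$$
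In particular, $\frac14$ cannot be replaced by a larger number in Theorem \ref{main}.\\
2) For the fiber group of a closed fibered hyperbolic $3$-manifold, $\frac12$ cannot be replaced by a smaller number.
\end{theorem}

\begin{proof}
1) Write $\Gamma=\langle a,b\rangle$. The knot group is $\Gamma\rtimes\langle t\rangle$, where $tgt^{-1}=\psi(g)$ with $\psi(a)=ab$ and $\psi(b)=bab$. As $\psi$ fixes $[a,b]$, the element $t$ is parabolic. Work in the upper half space, with $t(z)=z+\tau$.

We first bound $M$ from above. Put $g_m=\psi^m(a)=t^mat^{-m}$. It is a positive word of length at least $2^m$, and is a prefix of $g_{2m}$. By (H4), positive words give uniform quasigeodesics in $Y$. So $d_Y(o,[g_mo,g_{2m}o])\ge2^m/C-C$. In $X$, the points $at^{-m}o$ converge to $a(\infty)\ne\infty$. So $g_mo$ is at bounded Euclidean distance from the boundary point $m\tau$. Hence $[g_mo,g_{2m}o]$ contains a point whose height and horizontal distance from $o$ are both comparable to $m$. That point is within $\log m+C$ of $o$. This gives
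$$M(n)\le\log\log n+C.$$

Next we bound $\phi$ from below. Let $|g|_X\le R$. Replace each part of $[o,go]\subset X$ in a horoball by the straight segment on the horosphere. Between thick points at distance $r$, the new path has length at most $Ce^{r/2}$. The knot group acts cocompactly on the complement of the horoballs. So the path spells $g$ as a word in $a,b,t$ of length at most $Ce^{R/2}$.

Consider the exponent sum of $t$ along this word. It vanishes at both ends, and each thick point of $[o,go]$ is within $R/2$ of an end. So its absolute value at thick points is at most $Ce^{R/4}$. It is affine on horospheres up to a bounded error, so the same bound holds for all prefixes. Thus $g$ is a product of at most $Ce^{R/2}$ elements $\psi^k(a^{\pm1})$, $\psi^k(b^{\pm1})$ with $|k|\le Ce^{R/4}$. Each has word length at most $3^{|k|}$. Therefore $\log|g|_Y\le Ce^{R/4}$, that is,
$$\phi(n)\ge4\log\log n-C.$$

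Combining these two bounds with $M(n)\ge\frac14\phi(n/C)-C$, we get $M(n)=\log\log n+O(1)$ and $\phi(n)=4\log\log n+O(1)$. Lemma \ref{modulus} gives $\omega(e^{-n})\asymp1/\log n$.

2) Here the injectivity radius is bounded below, so $\omega(e^{-n})\le Ce^{-\phi(n/C)/2}$. Suppose that also $\omega(e^{-n})\ge C^{-1}e^{-s\phi(Cn)}$ for some $0<s<\frac12$. Then $\phi(C^2n)\ge(\phi(n)-C)/(2s)$. Since $\phi\to\infty$, iteration shows that $\phi$ grows at least like a positive power of $n$. But conjugating a fixed element by powers of the monodromy gives $\phi(n)\le C\log n+C$, a contradiction.
\end{proof}

\end{document}
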